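\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\C{\mathbf{C}}
\def\F{\mathbf{F}}
\def\OL{\mathcal{O}}
\def\CC{\mathcal{C}}
\def\Qbar{\overline{\Q}}
\def\Fbar{\overline{\F}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\PGL{\mathrm{PGL}}
\def\PSL{\mathrm{PSL}}
\def\Gal{\mathrm{Gal}}
\def\Hom{\mathrm{Hom}}
\def\Aut{\mathrm{Aut}}
\def\Ind{\mathrm{Ind}}
\def\Sym{\mathrm{Sym}}
\def\Frob{\mathrm{Frob}}
\def\Proj{\mathrm{Proj}}
\def\Tr{\mathrm{Tr}}
\def\ad{\mathrm{ad}}
\def\rhobar{\overline{\rho}}
\def\psibar{\overline{\psi}}
\def\rbar{\overline{r}}
\def\Abar{\overline{A}}
\def\eps{\varepsilon}
\def\Remark{\medskip\noindent{\bf Remark.}\ }

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{df}[theorem]{Definition}
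\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Non-parallel Galois representations]{Non-parallel Galois representations over non-CM fields and the Fontaine--Mazur conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a field such as $\Q(\sqrt[3]{2})$, every irreducible two-dimensional geometric Galois representation should have parallel weight. Under hypotheses at $p$ and on the residual image, we prove this up to a bounded error in all sufficiently regular weights, over fields of odd prime degree with a complex place. For compatible families no such hypotheses are needed, and the field may be any field that has a complex place and no proper subfield other than $\Q$. We also prove a weaker constraint over every field that is not totally real. The bounds are ineffective.
\end{abstract}
\maketitle

\section{Introduction}

Calegari~\cite{Cal1} found that potential automorphy can show that certain Galois representations do not exist. He ruled out even representations of totally real fields, and representations of non-parallel weight of imaginary quadratic fields, assuming that they are ordinary, regular, and of large residual image. This note takes up the second problem over fields that are neither totally real nor CM. Over most such fields no automorphy lifting theorem is available.

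Let $F$ be a number field of degree $d$, with maximal totally real subfield $F^+$. Let
$$\rho: G_F \rightarrow \GL_2(\Qbar_p)$$
be \emph{geometric}: continuous, unramified almost everywhere, and de Rham above $p$. For $\tau: F \rightarrow \Qbar_p$, the \emph{gap} $k_\tau(\rho) \ge 0$ is the distance between the two $\tau$-Hodge--Tate weights of $\rho$. The \emph{depth} of $\rho$ is $\min_\tau k_\tau(\rho)$. The conjectures of Fontaine--Mazur~\cite{FM}, Langlands and Clozel~\cite{Clozel} predict the following form of Hodge symmetry (see Patrikis~\cite{Pat}).

\begin{conj} \label{conj:main}
If $\rho$ is irreducible and geometric, then $k_\tau(\rho)$ depends only on the restriction of $\tau$ to $F^+$.
\end{conj}

When $F^+ = \Q$, the conjecture says that all the gaps are equal, that is, that $\rho$ has parallel weight. Write $\Proj(\rhobar): G_F \rightarrow \PGL_2(\Fbar_p)$ for the projective residual representation, taken up to conjugacy. Our first result is the following.

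\begin{theorem} \label{theorem:prime}
Let $F$ be a field of odd prime degree $d$ with a complex place, and let $p > 2^d d + 1$. Suppose that we are in one of the following two cases.
\begin{enumerate}
\item The Galois closure of $F$ is solvable and $p$ splits completely in $F$. Let $\CC$ be the class of geometric $\rho$, ordinary above $p$, such that $\Proj(\rhobar)$ has image containing $\PSL_2(\F_p)$ and does not extend to $G_\Q$.
\item The prime $p$ is inert in $F$. Let $\CC$ be the class of geometric $\rho$, ordinary or potentially diagonalizable at $p$, such that $\Proj(\rhobar)$ has image containing $\PSL_2(\F_{p^f})$ for some $f \ge d-1$.
\end{enumerate}
Then there is a constant $B = B(F,p)$ such that every $\rho \in \CC$ of depth greater than $B$ satisfies
$$|k_\tau(\rho) - k_{\tau'}(\rho)| \le B \qquad \text{for all } \tau, \tau'.$$
\end{theorem}

The constant does not depend on the conductor of $\rho$, on its field of coefficients, or on $\rhobar$. The conditions on $\rho$ in case~(1) are those of Calegari's theorem for imaginary quadratic fields. For $F = \Q(\sqrt[3]{2})$ one may take $p = 31$ in case~(1) and $p = 37$ in case~(2). The next statement follows at once.

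\begin{corr} \label{corr:line}
Let $(a_\tau)$ and $(b_\tau)$ be integer vectors with every $b_\tau > 0$. If $(a_\tau + t b_\tau)$ is the vector of gaps of a member of $\CC$ for infinitely many positive integers $t$, then all the $b_\tau$ are equal.
\end{corr}

Over a general field we obtain part of the predicted symmetry. Call $\rho$ \emph{admissible} if it is geometric and potentially diagonalizable above $p$, and $\Proj(\rhobar)$ has image containing $\PSL_2(\F_p)$.

\begin{theorem} \label{theorem:general}
Let $F$ be any number field that is not totally real, and let $p > 4^d d$ be unramified in $F$. There are a constant $B$, a finite set $\Sigma$ of projective residual representations, and an equivalence relation $\sim$ on $\Hom(F,\Qbar_p)$ such that
\begin{enumerate}
\item $\sim$ is not equality, and is preserved by $G_{\Q_p}$ and by $\Aut(F)$;
\item if $\rho$ is admissible of depth greater than $B$ and $\Proj(\rhobar) \notin \Sigma$, then $|k_\tau(\rho) - k_{\tau'}(\rho)| \le B$ whenever $\tau \sim \tau'$.
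\end{enumerate}
\end{theorem}

If $F/\Q$ is Galois, all the classes of $\sim$ have the same size. The gap vectors in~(2) then lie within bounded distance of a single subspace of dimension at most $d/2$.

For compatible families, defined in section~\ref{section:families}, the local and residual conditions disappear.

\begin{theorem} \label{theorem:families}
Let $F$ be any number field that is not totally real. There are a constant $B$ and a field $F^+ \subseteq F_1 \subsetneq F$ with the following property. If $R$ is an irreducible weakly compatible family of two-dimensional representations of $G_F$, of depth greater than $B$, then $|k_\tau(R) - k_{\tau'}(R)| \le B$ whenever $\tau$ and $\tau'$ agree on $F_1$.
\end{theorem}

If no field lies strictly between $F^+$ and $F$, then $F_1 = F^+$, as Conjecture~\ref{conj:main} predicts. This is so when the Galois closure of $F$ has group $S_d$, and when $[F:F^+] = 2$. We do not assume that $R$ is pure. For pure families, Hodge symmetry follows formally from the fact that the coefficients may be taken in a CM field~\cite{PT}.

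\Remark These theorems fall short of Conjecture~\ref{conj:main}. They say nothing in small depth, they allow a bounded error, and the proofs give no value for $B$. Section~\ref{section:complements} explains where the error comes from.

\medskip

The published cases of Conjecture~\ref{conj:main} that come from automorphy, as far as we know, all concern CM fields. For ordinary representations of large image, they follow from~\cite{ACC,Qian} and Clozel's purity lemma. Calegari removed the ordinary hypothesis from his theorem on even representations in~\cite{Cal2}. The recent advances~\cite{AHTW,DT,Jiang,Th2} also take place over totally real or CM fields. Calegari and Mazur~\cite{CM} studied the directions in weight space of nearly ordinary families over general fields, and Childers~\cite{Childers} extended their work to other groups. The constraints on weights used there are those satisfied by automorphic or motivic points. Corollary~\ref{corr:line} gives such a constraint for points that are only assumed to be geometric.

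Here is the method. One would like to induce $\rho$ to a totally real or CM field. But if the gaps of $\rho$ are $(2t,t,t)$, then the induction has repeated weights, and potential automorphy is out of reach. Suppose, however, that there are counterexamples of arbitrarily large depth. Take a second one and permute its gaps, either by conjugating its coefficients or by passing to the Galois closure, so that they become (say) $(u,2u,u)$ with $u > 3t$. Up to a shift and a factor of two, the tensor product of the two representations has weights
$$\pm u \pm 2t, \qquad \pm 2u \pm t, \qquad \pm u \pm t$$
at the three embeddings. These are twelve distinct integers. The induction of the tensor product is therefore potentially automorphic, and we show that it cannot be.

Applying potential automorphy to a tensor product in order to reach a contradiction is Calegari's idea~\cite{Cal1,Cal2}. The use of auxiliary tensor factors to adjust weights goes back to Harris~\cite{Harris}; see also~\cite{BLGGT}. Playing one hypothetical counterexample against another is the device of Landau and Siegel, and, as usual, it costs effectivity.

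\medskip

Section~\ref{section:induced} contains two non-existence theorems for tuples of representations. We deduce Theorems~\ref{theorem:prime} and~\ref{theorem:general} in section~\ref{section:nonparallel}, and Theorem~\ref{theorem:families} in section~\ref{section:families}. The necessary group theory is postponed to section~\ref{section:image}.

The cyclotomic character has Hodge--Tate weight $-1$. A de Rham representation of a local Galois group is \emph{ordinary} if it is upper triangular and, for each $\tau$, the $\tau$-weights of the diagonal characters strictly increase. Potential diagonalizability is defined in~\cite[\S1.4]{BLGGT}. It may be checked after a finite extension, it holds for de Rham characters, and it is preserved by direct sums, tensor products, and automorphisms of the base field or of the coefficients. An ordinary two-dimensional representation with all gaps at least $2$ has Frobenius slopes differing by at least $2$. It is therefore potentially crystalline, and so potentially diagonalizable by~\cite[Lemma~1.4.3]{BLGGT}.

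\section{Induced Representations}
\label{section:induced}

\begin{df}
Let $E/E_0$ be an extension of number fields. A tuple $(\rho_1,\ldots,\rho_s)$ of two-dimensional geometric representations of $G_E$ is \emph{separated over $E_0$} if, for each embedding $\sigma: E_0 \rightarrow \Qbar_p$, the $2^s[E:E_0]$ integers
$$\sum_{i=1}^s \eps_i k_\tau(\rho_i), \qquad \eps \in \{\pm 1\}^s, \quad \tau: E \rightarrow \Qbar_p, \quad \tau|_{E_0} = \sigma,$$
are distinct.
\end{df}

\subsection{Induction to a totally real field}

\begin{theorem} \label{theorem:orthogonal}
Let $F$ be a number field, let $e = [F:F^+]$, and let $s \ge 2$ be even. Let $p \ge 2(2^s e + 1)$ be unramified in $F$, and let $\rho_1,\ldots,\rho_s$ be admissible representations of $G_F$. Suppose that
\begin{enumerate}
\item $\sum_i k_\tau(\rho_i)$ is even for every $\tau$, and $\prod_i \det \rho_i(c) = 1$ for every complex conjugation $c \in G_F$;
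\item the $\Proj(\rhobar_i)$ are pairwise non-conjugate;
\item $(\rho_1,\ldots,\rho_s)$ is separated over $F^+$.
\end{enumerate}
Then $F$ is totally real.
\end{theorem}

We need three known results. Let $K$ be an imaginary CM field, and let $c \in G_{K^+}$ be a complex conjugation. We consider representations $r: G_K \rightarrow \GL_N(\Qbar_p)$ obtained by restriction from a representation $\psi$ of $G_{K^+}$ that preserves a non-degenerate symmetric form $(\ ,\ )$. The form $\langle x,y \rangle = (x,\psi(c)y)$ is symmetric and satisfies $\langle r(g)x, r(cgc)y \rangle = \langle x,y \rangle$. Thus $r$ is polarized and totally odd in the sense of~\cite[\S2.1]{BLGGT}, whatever the trace of $\psi(c)$. One extends $\ad(r)$ to $G_{K^+}$ by letting $c$ act as minus the adjoint for $\langle\ ,\ \rangle$. If $\eta$ is the quadratic character of $K/K^+$, this gives
\begin{equation} \label{eq:ad}
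\ad(r) = \wedge^2 \psi \oplus (\Sym^2 \psi \otimes \eta).
\end{equation}

\begin{enumerate}
\item[(A)] (Barnet-Lamb, Gee, Geraghty and Taylor~\cite[Theorem~4.5.1]{BLGGT}.) Suppose that $p \ge 2(N+1)$ and $\zeta_p \notin K$. Suppose that $r$ is geometric, has distinct $\tau$-weights for each $\tau$, and is potentially diagonalizable above $p$, and that $\rbar|_{G_{K(\zeta_p)}}$ is irreducible. Then there is a CM extension $K'/K$, linearly disjoint from any given finite extension, such that $r|_{G_{K'}}$ is attached to a regular algebraic polarizable cuspidal representation.
\item[(B)] (Thorne~\cite{Th1}, following Allen~\cite{Allen} and Newton--Thorne~\cite{NT}.) If $r$ is attached to a regular algebraic polarizable cuspidal representation and $r|_{G_{K(\zeta_{p^\infty})}}$ is irreducible, then $H^1_f(K^+,\ad(r)) = 0$.
\item[(C)] (Poitou--Tate duality~\cite[II.2.2]{FPR}.) For a geometric representation $U$ of $G_{K^+}$, writing $h$ for the dimension of $H$, we have
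$$h^1_f(U) - h^1_f(U^\vee(1)) = h^0(U) - h^0(U^\vee(1)) + t(U) - \sum_{v | \infty} \dim U^{c_v},$$
where $t(U) = \sum_{v|p} \dim D_{\mathrm{dR},v}(U)/\mathrm{Fil}^0$.
\end{enumerate}

Now assume the hypotheses of Theorem~\ref{theorem:orthogonal}. Let $L$ be the Galois closure of $F/F^+$, and put $\mu = \prod_i \det \rho_i$.

\begin{lemma} \label{lemma:root}
There are a solvable totally real Galois extension $M/F^+$, linearly disjoint from $L(\zeta_p)$, and a geometric character $\chi$ of $G_{FM}$ with $\chi^2 = \mu|_{G_{FM}}$.
\end{lemma}

\begin{proof}
The character $\mu$ takes values in $\OL^\times$, where $\OL$ is the ring of integers of a finite extension of $\Q_p$. The square roots of the elements of $\OL^\times$ form a profinite central extension of $\OL^\times$ by $\{\pm 1\}$. The obstruction to finding a continuous square root of $\mu$ therefore lies in $H^2(G_F,\{\pm 1\}) = \mathrm{Br}(F)[2]$. By hypothesis~(1), it vanishes at the real places.

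Let $T$ be the finite set of places of $F^+$ lying below a place where the obstruction is non-zero. By~\cite[Lemma~4.1.2]{CHT}, there is a solvable totally real Galois extension $M/F^+$, linearly disjoint from $L(\zeta_p)$, whose completions above $T$ are unramified of degree $2 \cdot e!$. The local degrees of $FM/F$ above $T$ are even, so the obstruction dies over $FM$.

Let $\chi$ be a square root. Like any continuous $p$-adic character, it is unramified almost everywhere. The $\tau$-weight of $\mu$ has the parity of $\sum_i k_\tau(\rho_i)$, so $\chi$ has integral Sen weights. A character with integral Sen weights is Hodge--Tate, and hence de Rham.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:orthogonal}]
Since $p$ is unramified in $F$, the fields $F$ and $F^+(\zeta_p)$ are linearly disjoint over $F^+$. By the choice of $M$, the fields $FM$ and $M(\zeta_p)$ are linearly disjoint over $M$, and $[FM:M] = e$. Since $p > e$, each composition factor of $\Gal(LM(\zeta_p)/F)$ is abelian or of order prime to $p$. By Lemma~\ref{lemma:tensor}, $\bigotimes_i \rhobar_i$ is irreducible on $G_{LM(\zeta_p)}$. Lemma~\ref{lemma:twist} then supplies a quadratic character $\xi$ of $G_{FM}$ such that, if we put
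$$A = \Big( \bigotimes_{i=1}^s \rho_i|_{G_{FM}} \Big) \otimes \chi^{-1} \xi, \qquad \psi = \Ind_{G_{FM}}^{G_M} A,$$
the representation $\psibar|_{G_{M(\zeta_p)}}$ is irreducible. Let $N = 2^s e$ be the dimension of $\psi$.

Each $\rho_i$ preserves an alternating form up to $\det \rho_i$. As $s$ is even, $A$ preserves a non-degenerate symmetric form. So does $\psi$, in such a way that the $e$ translates of $A$ are mutually orthogonal. The weights of $A$ at an embedding extending $\tau$ are the numbers $\frac12 \sum_i \eps_i k_\tau(\rho_i)$. By hypothesis~(3), $\psi$ has distinct weights at each embedding of $M$. Above $p$, after a finite extension, $\psi$ is a direct sum of conjugates of restrictions of $A$, so it is potentially diagonalizable.

Let $D$ be the compositum of $LM(\zeta_p)$ and the field cut out by $\psibar$. Choose a CM quadratic extension $K/M$ not contained in $D$; then $\zeta_p \notin K$. Apply~(A) to $\psi|_{G_K}$, avoiding $DK$. We obtain a CM field $K'$, linearly disjoint from $D$ over $M$, such that $r = \psi|_{G_{K'}}$ is automorphic. Put $M' = K'^{+}$ and $F' = FM'$, so that $\psi|_{G_{M'}}$ is induced from $A|_{G_{F'}}$.

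The representation $\rbar$ is irreducible on $G_{K'(\zeta_p)}$. It remains irreducible on $G_{K'(\zeta_{p^\infty})}$ by Clifford theory, because the quotient is a procyclic pro-$p$ group and $p \nmid N$. Let $U = \ad(r)$, viewed as a representation of $G_{M'}$. By~(B), $h^1_f(U) = 0$.

We apply~(C) to $U$, which is self-dual. The invariants of $G_{K'(\zeta_{p^\infty})}$ in $U$ are the scalars, on which $G_{M'}$ acts by the quadratic character $\eta$ of $K'/M'$. Hence $h^0(U) = h^0(U(1)) = 0$. The weights of $\psi$ are distinct, so
$$t(U) = [M':\Q]\, N(N-1)/2.$$
By~\eqref{eq:ad}, a complex conjugation $c$ has trace $-\Tr\, \psi(c^2) = -N$ on $U$, so its fixed space has dimension $N(N-1)/2$. The right side of~(C) is therefore zero, and
$$h^1_f(U) = h^1_f(U(1)) = 0.$$

Let $U_0 \subset U$ be the space of endomorphisms that act by a scalar on each of the $e$ translates of $A$. These endomorphisms are self-adjoint for the symmetric form on $\psi$. By~\eqref{eq:ad},
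$$U_0 \simeq \big(\Ind_{G_{F'}}^{G_{M'}} \mathbf{1}\big) \otimes \eta.$$
The trace form on $U$ is non-degenerate on $U_0$, so $U_0$ is a direct summand of $U$. Consequently $h^0$ and $h^1_f$ vanish for both $U_0$ and $U_0^\vee(1)$. Also $t(U_0) = 0$, since $U_0$ has finite image. Formula~(C) for $U_0$ now reads
$$0 = \sum_{v | \infty} \dim U_0^{c_v}.$$
Since $\eta(c_v) = -1$, the dimension of $U_0^{c_v}$ is the number of complex places of $F'$ above $v$. So $F'$ is totally real, and so is $F$.
\end{proof}

\Remark In concrete terms, a complex place of $F'$ would give a unit of $F'K'$ no power of which lies in $F'$. Its Kummer class would give a non-zero element of $H^1_f(M',U(1))$.

\subsection{Induction to a CM field}
\label{section:cyclic}

Let $F$ be a field of odd prime degree $d$, with a complex place, whose Galois closure $L$ over $\Q$ is solvable. The group $\Gamma = \Gal(L/\Q)$ is a subgroup of $\F_d \rtimes \F_d^\times$ containing the group $\langle \gamma \rangle$ of translations. Let $K$ be the fixed field of $\gamma$, so that $L = FK$ and $L/K$ is cyclic of degree $d$. Complex conjugation acts as a map $x \mapsto b - x$. Thus $K$ is an imaginary abelian field, and hence CM, while complex conjugation is not central in $\Gamma$.

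\begin{theorem} \label{theorem:cyclic}
Let $s \ge 2$, and let $p \ge 2(2^s d + 1)$ split completely in $L$. There is no tuple $(\rho_1,\ldots,\rho_s)$ of two-dimensional geometric representations of $G_L$ such that
\begin{enumerate}
\item each $\rho_i$ is ordinary above $p$, and $\det \rho_i$ has the same weight at every embedding;
\item the $\Proj(\rhobar_i)$ have images containing $\PSL_2(\F_p)$ and are pairwise non-conjugate;
\item $(\rho_1,\ldots,\rho_s)$ is separated over $K$.
\end{enumerate}
\end{theorem}

This time the induced representation need not be polarized. We use Qian's theorem~\cite[Theorem~1.4]{Qian}, in which the lifting theorem of Miagkov and Thorne~\cite{MT} allows one to replace ``enormous'' by ``adequate''.

\begin{enumerate}
\item[(D)] Let $K$ be a CM field, let $p > N$, and let $r: G_K \rightarrow \GL_N(\Qbar_p)$ be geometric and ordinary above $p$. Suppose that $\rbar$ is irreducible and decomposed generic, that $\rbar(G_{K(\zeta_p)})$ is adequate, and that $\rbar(\sigma)$ is scalar for some $\sigma \in G_K \smallsetminus G_{K(\zeta_p)}$. Then there is a CM extension $K'/K$, linearly disjoint from any given finite extension, such that $r|_{G_{K'}}$ is attached to a regular algebraic cuspidal representation.
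\end{enumerate}

Here \emph{decomposed generic} means that some prime $\ell \ne p$ splits completely in $K$, and that, at each $v | \ell$, the representation $\rbar$ is unramified and no ratio of two eigenvalues of Frobenius is equal to $\ell$.

\begin{proof}[Proof of Theorem~\ref{theorem:cyclic}]
Suppose that such a tuple exists. By Lemmas~\ref{lemma:tensor} and~\ref{lemma:twist}, there is a quadratic character $\xi$ of $G_L$ such that the reduction of
$$\psi = \Ind_{G_L}^{G_K} (\rho_1 \otimes \cdots \otimes \rho_s \otimes \xi)$$
is irreducible on $G_{K(\zeta_p)}$. Let $N = 2^s d$. Since $p \ge 2(N+1)$, the group $\psibar(G_{K(\zeta_p)})$ is adequate~\cite{GHTT}. The other residual conditions of~(D) are checked in Lemma~\ref{lemma:generic}.

By hypotheses~(1) and~(3), $\psi$ has distinct weights at each embedding of $K$. At a place above $p$ the decomposition group is $G_{\Q_p}$, and $\psi$ is a direct sum of tensor products of ordinary representations. An ordinary representation of $G_{\Q_p}$ has a stable increasing filtration whose $h$-th graded piece has the single weight $h$. Such filtrations pass to tensor products and direct sums. For $\psi$ the graded pieces have dimension at most one, so $\psi$ is ordinary.

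By~(D), there are a CM field $K'$, linearly disjoint from $L$ over $K$, and a regular algebraic cuspidal representation $\Pi$ for $\GL(N)/K'$ attached to $\psi|_{G_{K'}}$. Put $L' = LK'$. The representation $\psi|_{G_{K'}}$ is invariant under twisting by the characters of $\Gal(L'/K')$. By strong multiplicity one, so is $\Pi$. By~\cite[Ch.~3, Theorems~4.2 and~5.1]{AC}, the base change of $\Pi$ to $L'$ is the isobaric sum of the $d$ conjugates of a cuspidal representation $\pi$ for $\GL(2^s)/L'$.

For $\delta: L' \rightarrow \C$, let $a(\delta)$ be the multiset of exponents of $z$ in the Langlands parameter of $\pi$ at $\delta$. As $\delta$ runs through the embeddings above a fixed embedding of $K'$, the $a(\delta)$ together give the exponents of $\Pi$. These are $N$ distinct elements of $\frac12 + \Z$. Hence $\pi$ is regular algebraic, and
\begin{equation} \label{eq:disjoint}
a(\delta) \cap a(\delta') = \varnothing \quad \text{if } \delta \ne \delta' \text{ and } \delta|_{K'} = \delta'|_{K'}.
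\end{equation}

We finish with an argument of Patrikis~\cite[\S2.4]{Pat}. By~\cite[Th\'eor\`eme~3.13]{Clozel}, each $\Aut(\C)$-conjugate of $\pi$ is regular algebraic and cuspidal, with the conjugate infinity type. Apply the purity lemma~\cite[Lemme~4.9]{Clozel} to all these conjugates. For every conjugate $c$ of complex conjugation in $\Aut(\C)$, we get
$$a(c\delta) = w - a(\delta) \qquad \text{for all } \delta.$$
Summing over $\delta$ shows that $w$ does not depend on $c$. Hence $a(cc'\delta) = a(\delta)$ for any two such elements $c$ and $c'$. The product $cc'$ is trivial on the CM field $\delta(K')$. Since complex conjugation is not central in $\Gamma$, we may choose $c$ and $c'$ so that $cc'$ is non-trivial on $\delta(L)$. This contradicts~\eqref{eq:disjoint}.
\end{proof}

\section{Non-parallel Representations}
\label{section:nonparallel}

We now extract separated tuples from infinite sequences of counterexamples. Let $T$ be a finite set. Call a sequence of functions $k^{(n)}: T \rightarrow \Z_{>0}$ \emph{steady} if
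\begin{enumerate}
\item $k^{(n)}(\tau) \rightarrow \infty$ for each $\tau \in T$;
\item for each $\tau,\tau' \in T$, the difference $k^{(n)}(\tau) - k^{(n)}(\tau')$ is either constant or tends to infinity in absolute value.
\end{enumerate}
When the difference is not constant, we say that the sequence \emph{separates} $\tau$ and $\tau'$. Not being separated is an equivalence relation. Any sequence satisfying~(1) has a steady subsequence.

\begin{lemma} \label{lemma:scales}
Let $k_1,\ldots,k_s$ be steady sequences, with repetitions allowed. Choose $n_1,\ldots,n_s$ in turn, each sufficiently large in terms of its predecessors. Then
$$\sum_i \eps_i k_i^{(n_i)}(\tau) \ne \sum_i \eps'_i k_i^{(n_i)}(\tau')$$
for all $\tau,\tau' \in T$ and $\eps,\eps' \in \{\pm 1\}^s$ such that either $\eps \ne \eps'$ or some $k_i$ separates $\tau$ and $\tau'$.
\end{lemma}

\begin{proof}
There are finitely many quadruples $(\tau,\tau',\eps,\eps')$ to consider. For each one, put
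$$a_i(n) = \eps_i k_i^{(n)}(\tau) - \eps_i' k_i^{(n)}(\tau').$$
Each $a_i$ is constant or tends to infinity in absolute value, and at least one is not constant. Let $C$ bound the sum of the absolute values of the constant $a_i$, for all quadruples. Choose $n_i$ so large that, for all quadruples for which $a_i$ is not constant,
$$|a_i(n_i)| > C + 2 \sum_{j < i} \max_{\tau \in T} k_j^{(n_j)}(\tau).$$
In the sum $\sum_i a_i(n_i)$, the last non-constant term is then larger in absolute value than all the others together.
\end{proof}

\begin{lemma} \label{lemma:cycle}
Let $d$ be prime, and let $k$ be a steady sequence on $\Z/d\Z$ that separates some pair. Then any two distinct elements of $\Z/d\Z$ are separated by one of the translates $x \mapsto k^{(n)}(x+j)$ with $0 \le j \le d-2$.
\end{lemma}

\begin{proof}
Let $x \ne y$. Since $d$ is prime, the $d$ pairs $(x+j,y+j)$ are the edges of a cycle through all of $\Z/d\Z$. Any $d-1$ of them form a connected graph. If $k$ separated none of these $d-1$ pairs, it would separate no pair at all.
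\end{proof}

The \emph{parity} of $\rho$ consists of the classes $k_\tau(\rho) \bmod 2$ and the signs $\det \rho(c_v)$ at the real places $v$. There are finitely many parities. A sequence of representations is \emph{steady} if its parity is constant and its sequence of gap functions is steady.

\begin{proof}[Proof of Theorem~\ref{theorem:prime}]
Suppose that no $B$ exists. For each $n \ge 1$, there is then some $\rho^{(n)} \in \CC$ of depth greater than $n$ with two gaps differing by more than $n$. After passing to a subsequence, we may assume that $\rho^{(n)}$ is steady and separates some pair of embeddings.

Put $s = d-1$. This is even, and $p \ge 2(2^s d + 1)$ by assumption. The field $F$ has a real place, so each $\det \rho^{(n)}$ is a power of the cyclotomic character times a character of finite order. In particular, $k_\tau(\rho^{(n)}) \bmod 2$ does not depend on $\tau$.

\medskip

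\noindent \emph{Case} (1). We use the notation of section~\ref{section:cyclic}; note that $p$ splits completely in $L$. For $g \in \Gamma$ and a representation $r$ of $G_L$, let $r^g$ be the conjugate representation, normalized so that $k_\delta(r^g) = k_{\delta g}(r)$. Write $r^{(n)} = \rho^{(n)}|_{G_L}$. Since $L/F$ is abelian, the image of $\Proj(\rbar^{(n)})$ still contains $\PSL_2(\F_p)$.

For fixed $n$, the conjugates of $\Proj(\rbar^{(n)})$ by the $d$ powers of $\gamma$ are pairwise non-conjugate. Otherwise its class would be fixed by $\gamma$ as well as by $\Gal(L/F)$, and so by $\Gamma$. By Lemma~\ref{lemma:extend}, it would then extend to $G_\Q$, and the extension would agree with $\Proj(\rhobar^{(n)})$ on $G_F$. This is excluded by the definition of $\CC$.

After passing to a subsequence, either the classes $\Proj(\rbar^{(n)})$ are all equal, or they lie in distinct $\Gamma$-orbits. In both cases, for any distinct indices $n_0,\ldots,n_{d-2}$, the representations
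$$(r^{(n_j)})^{\gamma^j}, \qquad 0 \le j \le d-2,$$
satisfy conditions~(1) and~(2) of Theorem~\ref{theorem:cyclic}.

Fix $\delta: L \rightarrow \Qbar_p$. The embeddings that agree with $\delta$ on $K$ are the $\delta\gamma^x$ for $x \in \Z/d\Z$. Their restrictions to $F$ are the $d$ embeddings of $F$. The sequence $k^{(n)}(x) = k_{\delta\gamma^x}(r^{(n)})$ is therefore steady and separates some pair. The gap of $(r^{(n)})^{\gamma^j}$ at $\delta\gamma^x$ is $k^{(n)}(x+j)$. By Lemmas~\ref{lemma:cycle} and~\ref{lemma:scales}, we can choose the $n_j$ so that our tuple is separated over $K$. This contradicts Theorem~\ref{theorem:cyclic}.

\medskip

\noindent \emph{Case} (2). The $\rho^{(n)}$ have depth at least $2$, so they are admissible. Let $\varphi \in G_{\Q_p}$ lift Frobenius, and write $\varphi\rho$ for the result of applying $\varphi$ to the matrix entries of $\rho$. This operation preserves admissibility, and $k_{\varphi\tau}(\varphi\rho) = k_\tau(\rho)$.

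As $p$ is inert, we can identify $\Z/d\Z$ with $\Hom(F,\Qbar_p)$ by $x \mapsto \varphi^{-x}\tau_0$. If $k^{(n)}(x)$ is the gap of $\rho^{(n)}$ at $x$, then the gap of $\varphi^j\rho^{(n)}$ at $x$ is $k^{(n)}(x+j)$. Each $\Proj(\rhobar^{(n)})$ has a finite orbit under Frobenius. So we may assume that these classes are either all equal or in distinct orbits. By Lemmas~\ref{lemma:cycle} and~\ref{lemma:scales}, there are distinct indices $n_j$ such that the tuple
$$\varphi^j \rho^{(n_j)}, \qquad 0 \le j \le d-2,$$
is separated over $F^+ = \Q$.

We check the other conditions of Theorem~\ref{theorem:orthogonal}. Condition~(1) holds because $s$ is even and all the members of the tuple have the same parity. Condition~(2) is clear if the orbits are distinct. Suppose instead that all the $\Proj(\rhobar^{(n)})$ are equal. The values of $\Tr^2/\det$ on their common image include every square in $\F_{p^f}$, and these generate $\F_{p^f}$. If the twists by $\varphi^j$ and $\varphi^{j'}$ are conjugate, then $\varphi^{j-j'}$ fixes these values, so $f$ divides $j-j'$. Since $f \ge d-1$, this forces $j = j'$.

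Theorem~\ref{theorem:orthogonal} now shows that $F$ is totally real, which is false.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:general}]
Declare $\tau \sim \tau'$ if $\tau$ and $\tau'$ agree on $F^+$ and the conclusion of~(2) holds for this pair, for some $B$ and some finite $\Sigma$. This is an equivalence relation. There are finitely many pairs, so one choice of $B$ and $\Sigma$ serves for all of them. The groups $G_{\Q_p}$ and $\Aut(F)$ permute the admissible representations and preserve depth, so they preserve $\sim$. It remains to show that $\sim$ is not equality.

Suppose that it is, and let $\tau \ne \tau'$ agree on $F^+$. We can then choose, one after another, admissible representations $\rho^{(n)}$ of depth greater than $n$, with $|k_\tau - k_{\tau'}| > n$, and with $\Proj(\rhobar^{(n)})$ different from all its predecessors. A subsequence is steady and separates $\tau$ and $\tau'$.

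Start with the partition of $\Hom(F,\Qbar_p)$ given by restriction to $F^+$. As long as some part contains two embeddings, choose a sequence as above that separates them, and split every part according to that sequence. The number of parts increases at each step. After $m$ steps, with $1 \le m \le d-1$, all the parts are singletons.

Take each of these $m$ sequences twice, and let $s = 2m$. Lemma~\ref{lemma:scales} gives a tuple $(\rho_1,\ldots,\rho_s)$ that is separated over $F^+$. Since the residual classes within each sequence are distinct, we can take the indices large enough that the $\Proj(\rhobar_i)$ are pairwise non-conjugate. The $\rho_i$ come in pairs of equal parity, so condition~(1) of Theorem~\ref{theorem:orthogonal} holds. Finally,
$$2(2^s e + 1) \le 2(4^{d-1} d + 1) < p.$$
Hence $F$ is totally real, a contradiction.
\end{proof}

\section{Compatible Families}
\label{section:families}

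We use the definition of~\cite[\S5.1]{BLGGT}, indexed by embeddings of $\Qbar$.

\begin{df}
A \emph{weakly compatible family} $R$ of two-dimensional representations of $G_F$ consists of
\begin{enumerate}
\item a number field $E \subset \Qbar$, a finite set $S$ of primes of $F$, and a monic quadratic polynomial $Q_v \in E[X]$ for each $v \notin S$;
\item a multiset $H_\tau$ of two integers for each $\tau: F \rightarrow \Qbar$;
\item for each prime $p$ and each $\iota: \Qbar \rightarrow \Qbar_p$, a semisimple geometric representation $\rho_\iota: G_F \rightarrow \GL_2(\Qbar_p)$.
\end{enumerate}
The $\iota\tau$-weights of $\rho_\iota$ are required to be $H_\tau$. For $v \notin S$, we require that $\rho_\iota$ be crystalline at $v$ if $v | p$, and otherwise that it be unramified at $v$, with $\Frob_v$ having characteristic polynomial $\iota(Q_v)$.
\end{df}

We call $R$ irreducible if every $\rho_\iota$ is irreducible. The gaps $k_\tau(R)$ and the depth of $R$ are read off from the $H_\tau$. The parity of $R$ is also well defined. Indeed, if $F$ has a real place, then $\det \rho_\iota$ is a fixed power of the cyclotomic character times $\iota \circ \theta$, for a character $\theta$ of finite order that does not depend on $\iota$.

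\begin{lemma} \label{lemma:small}
Let $R$ be irreducible. If the Zariski closure of the image of some $\rho_\iota$ does not contain $\SL_2$, then $k_\tau(R)$ depends only on $\tau|_{F^+}$.
\end{lemma}

\begin{proof}
The identity component of the Zariski closure is a torus. So $\rho_\iota$ becomes a sum $\chi_1 \oplus \chi_2$ of geometric characters over a finite Galois extension of $F$. By irreducibility, $\chi_1$ and $\chi_2$ are conjugate under $G_F$. They therefore come from algebraic Hecke characters of the same weight $w$. For every complex conjugation $c \in G_\Q$, the Hodge--Tate weights of $\chi_i$ at an embedding and at its composite with $c$ add up to $w$. It follows that $k_{c\tau}(R) = k_\tau(R)$. The complex conjugations topologically generate the absolute Galois group of the maximal totally real subfield of $\Qbar$. The orbits of this group on $\Hom(F,\Qbar)$ are the fibres of restriction to $F^+$.
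\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:families}]
For $\tau,\tau': F \rightarrow \Qbar$, declare $\tau \sim \tau'$ if they agree on $F^+$ and there is a constant $B$ such that $|k_\tau(R) - k_{\tau'}(R)| \le B$ for all irreducible $R$ of depth greater than $B$. If $\sigma \in G_\Q$, then the data $\sigma(Q_v)$, $H_{\sigma^{-1}\tau}$ and $\rho_{\iota\sigma}$ form another irreducible family of the same depth. So $\sim$ is a $G_\Q$-invariant equivalence relation. By Galois theory, it is the relation of agreeing on some field $F^+ \subseteq F_1 \subseteq F$. We must show that $F_1 \ne F$.

Suppose that $F_1 = F$. Then any two distinct embeddings that agree on $F^+$ are separated by a steady sequence of irreducible families, every member of which has different gaps at those two embeddings. Select and double such sequences as in the proof of Theorem~\ref{theorem:general}. Lemma~\ref{lemma:scales} gives families $R_1,\ldots,R_s$, with $s \ge 2$ even, whose members $\rho_{1,\iota},\ldots,\rho_{s,\iota}$ satisfy conditions~(1) and~(3) of Theorem~\ref{theorem:orthogonal} for every $\iota$. It remains to choose $p$.

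By Lemma~\ref{lemma:small}, no $R_i$ is induced or a twist of an Artin representation. By~\cite[Lemma~7.1.3]{ACC}, there is a set of primes $p$ of Dirichlet density one for which the image of every $\rhobar_{i,\iota}$ contains $\SL_2(\F_p)$. For large $p$, the field $F$ is unramified at $p$, and the $\rho_{i,\iota}$ are crystalline with weights in an interval of length $p-2$. They are then potentially diagonalizable by~\cite[Lemma~1.4.3]{BLGGT}.

Finally, let $i \ne j$. Separatedness forces $k_\tau(R_i) \ne k_\tau(R_j)$, so the semisimple representations $\ad^0(\rho_{i,\iota})$ and $\ad^0(\rho_{j,\iota})$ are not isomorphic. By the Chebotarev density theorem, there is a prime $v$ at which $\Tr(\Frob_v)^2/\det(\Frob_v) \in \Qbar$ takes different values for $R_i$ and $R_j$. For large $p$ these two algebraic numbers remain distinct modulo every prime above $p$. Then $\Proj(\rhobar_{i,\iota})$ and $\Proj(\rhobar_{j,\iota})$ are not conjugate.

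Theorem~\ref{theorem:orthogonal} thus applies for a suitable $p$, and shows that $F$ is totally real. This is a contradiction.
\end{proof}

\section{Complements}
\label{section:complements}

The bounded error cannot be removed by a better choice of tuple. Let $F$ be a complex cubic field, and fix $a \ne 0$. Suppose that every counterexample has gaps $(t+a,t,t)$, up to order, for some $t$. Given a tuple of these, let $m_x$ be the number of members whose exceptional gap is at the embedding $x$. Two of the three numbers $m_x$ have the same parity, say $m_1$ and $m_2$. The difference between the signed sums of gaps at the embeddings $1$ and $2$ is a sum of $m_1 + m_2$ terms $\pm a$, with signs that we may choose freely. So it vanishes for some choice of signs, and the tuple is not separated.

The argument also says nothing about complex conjugation. Representations of parallel weight separate no embeddings, however many of them one has. In particular, we cannot answer the following.

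\begin{question}
Let $\rho$ be an admissible representation of $G_{\Q(\sqrt[3]{2})}$ of large parallel weight. Is $\rho$ odd at the real place?
\end{question}

\section{The image of $\psibar$}
\label{section:image}

In this section $p > 5$. By Dickson's theorem, a finite subgroup $P$ of $\PGL_2(\Fbar_p)$ containing $\PSL_2(\F_p)$ is conjugate to $\PSL_2(\F_q)$ or $\PGL_2(\F_q)$, for some power $q$ of $p$. Its \emph{socle} $S \simeq \PSL_2(\F_q)$ is simple, lies in every non-trivial normal subgroup of $P$, and has trivial centralizer in $\PGL_2(\Fbar_p)$. We also use a standard consequence of Goursat's lemma: a subgroup of a product of non-abelian finite simple groups that surjects onto each factor is a product of diagonal subgroups. In particular, it is perfect.

\begin{lemma} \label{lemma:extend}
Let $H$ be an open normal subgroup of a profinite group $G$, and let $\alpha: H \rightarrow \PGL_2(\Fbar_p)$ be a continuous homomorphism whose image has trivial centralizer. Then $\alpha$ has at most one extension to $G$. It has one if its conjugacy class is $G$-invariant.
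\end{lemma}

\begin{proof}
An extension must send $g$ to an element $y$ with $y\alpha(h)y^{-1} = \alpha(ghg^{-1})$ for all $h \in H$. There is at most one such $y$. If there is one for every $g$, then uniqueness shows that $g \mapsto y$ is a homomorphism extending $\alpha$.
\end{proof}

\begin{lemma} \label{lemma:tensor}
Let $\rhobar_1,\ldots,\rhobar_s: G_E \rightarrow \GL_2(\Fbar_p)$ have projective images containing $\PSL_2(\F_p)$, and suppose that the $\Proj(\rhobar_i)$ are pairwise non-conjugate. Let $E'/E$ be a finite Galois extension whose group has only composition factors that are abelian or of order prime to $p$. Then $\bigotimes_i \rhobar_i$ is irreducible on $G_{E'}$.
\end{lemma}

\begin{proof}
Let $S_i$ be the socle of the projective image of $\rhobar_i$. It is not a composition factor of $\Gal(E'/E)$, so the projective image of $G_{E'}$ contains it. Let $H \subseteq G_{E'}$ be the subgroup of elements that map into $\prod_i S_i$. Then $H$ is normal in $G_E$. It surjects onto each $S_i$, because $G_{E'}/H$ is abelian.

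The image of $H$ is a product of diagonal subgroups, indexed by the blocks of a partition of $\{1,\ldots,s\}$. An outer tensor product of irreducible projective representations is irreducible, so it suffices to treat one block. There $H$ acts through a single quotient $\PSL_2(\F_{p^f})$. Every automorphism of this group is a field automorphism followed by conjugation in $\PGL_2$. So each $\Proj(\rhobar_i)|_H$ in the block is conjugate to the twist of the standard projective representation by $\Frob^{a_i}$, for some $a_i \in \Z/f\Z$.

If $a_i = a_j$, then $\Proj(\rhobar_i)$ and $\Proj(\rhobar_j)$ are conjugate on $H$. By Lemma~\ref{lemma:extend} they are conjugate on $G_E$, so $i = j$. The $a_i$ are therefore distinct, and the tensor product is irreducible by Steinberg's tensor product theorem.
\end{proof}

\begin{lemma} \label{lemma:twist}
Let $E/E_0$ be an extension of number fields with Galois closure $\widetilde{E}$, and suppose that $E$ and $E_0(\zeta_p)$ are linearly disjoint over $E_0$. Let $\Abar$ be a continuous representation of $G_E$ over $\Fbar_p$ that is irreducible on $G_{\widetilde{E}(\zeta_p)}$. Then there is a quadratic character $\xi$ of $G_E$ such that $\Ind_{G_E}^{G_{E_0}} (\Abar \otimes \xi)$ is irreducible on $G_{E_0(\zeta_p)}$.
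\end{lemma}

\begin{proof}
Choose a prime $u \nmid 2p$ of $E_0$ that splits completely in $E$ and above which $\Abar$ is unramified. Choose $a \in E$ with valuation $1$ at one prime above $u$ and valuation $0$ at the others. Let $\xi$ be the character of $E(\sqrt{a})/E$.

On $G_{\widetilde{E}(\zeta_p)}$, the induced representation is a sum of irreducible representations indexed by $G_{E_0}/G_E$. An inertia group above $u$ lies in $G_{\widetilde{E}(\zeta_p)}$ and acts non-trivially on exactly one summand. Every summand is singled out in this way by some inertia group above $u$. So the summands are pairwise non-isomorphic. By the disjointness hypothesis, $G_{E_0(\zeta_p)}$ permutes them transitively.
\end{proof}

\begin{lemma} \label{lemma:generic}
The representation $\psibar$ in the proof of Theorem~\ref{theorem:cyclic} is decomposed generic, and $\psibar(\sigma)$ is scalar for some $\sigma \in G_K \smallsetminus G_{K(\zeta_p)}$.
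\end{lemma}

\begin{proof}
Let $\rbar$ run through the $\Gamma$-conjugates of $\rhobar_1,\ldots,\rhobar_s$. Write $P_{\rbar}$ for the projective image of $\rbar$ and $S_{\rbar}$ for its socle. Let $X$ be the group of characters of $G_L$ generated by the ratios $\det \rbar^{\gamma}/\det \rbar$. It is stable under $\Gamma$, and it is killed by the norm $\theta \mapsto \prod_{x \in \Z/d\Z} \theta^{\gamma^x}$.

Let $D_0/L$ be the abelian extension cut out by $X$ and by the maps $G_L \rightarrow P_{\rbar}/S_{\rbar}$, whose targets have order at most two. Let $D$ be the compositum of $D_0$ and the fields cut out by the $\Proj(\rbar)$. Then $D$ is Galois over $\Q$. The group $\Gal(D/D_0)$ is a subgroup of $\prod S_{\rbar}$ that surjects onto each factor, so it is perfect. Hence $D \cap L(\zeta_p) \subseteq D_0$.

Let $\omega$ be the mod $p$ cyclotomic character of $G_L$, which has order $p-1$. If $\omega^a$ factors through $\Gal(D_0/L)$, then $\omega^{2a} \in X$, and taking norms gives $\omega^{2ad} = 1$. It follows that $[D \cap L(\zeta_p):L] \le 2d$. So the cyclic group $\omega(G_D)$ has order at least $(p-1)/2d > 2$. Choose $g \in G_D$ with $\omega(g)^2 \ne 1$, and put $\sigma = g^2$.

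Any $h \in G_D$ acts on each $\rbar$ by a scalar whose square is $\det \rbar(h)$. So $h^2$ acts on the $d$ summands of $\psibar|_{G_L}$ by the scalars $\prod_i \det \rhobar_i^{\gamma^x}(h)$, for $x \in \Z/d\Z$. These scalars are equal, because $h$ is killed by $X$. Since $G_D$ is normal in $G_\Q$, every $G_\Q$-conjugate of $\sigma$ acts on $\psibar$ by a scalar.

Take a finite Galois extension of $\Q$ containing $D(\zeta_p)$ and the field cut out by $\psibar$. Let $\ell$ be an unramified prime whose Frobenius class in this extension is that of $\sigma$. Then $\ell$ splits completely in $K$, and $\psibar(\Frob_v)$ is scalar for every $v | \ell$. Since $\ell \not\equiv 1 \bmod p$, no ratio of eigenvalues is equal to $\ell$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHTW} L.~A'Campo, B.~Hevesi, J.~Thorne and D.~Whitmore, \emph{Local-global compatibility of automorphic Galois representations over CM fields at $p$}, arXiv:2607.11763.

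\bibitem{Allen} P.~Allen, \emph{Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. \textbf{165} (2016).

\bibitem{ACC} P.~Allen, F.~Calegari, A.~Caraiani, T.~Gee, D.~Helm, B.~Le~Hung, J.~Newton, P.~Scholze, R.~Taylor and J.~Thorne, \emph{Potential automorphy over CM fields}, Ann. of Math. \textbf{197} (2023).

\bibitem{AC} J.~Arthur and L.~Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies \textbf{120}, 1989.

\bibitem{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. \textbf{179} (2014).

\bibitem{Cal1} F.~Calegari, \emph{Even Galois representations and the Fontaine--Mazur conjecture}, Invent. Math. \textbf{185} (2011).

\bibitem{Cal2} F.~Calegari, \emph{Even Galois representations and the Fontaine--Mazur conjecture. II}, J. Amer. Math. Soc. \textbf{25} (2012).

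\bibitem{CM} F.~Calegari and B.~Mazur, \emph{Nearly ordinary Galois deformations over arbitrary number fields}, J. Inst. Math. Jussieu \textbf{8} (2009).

\bibitem{Childers} K.~Childers, \emph{Galois deformation spaces with a sparsity of automorphic points}, arXiv:2001.04956.

\bibitem{Clozel} L.~Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

\bibitem{CHT} L.~Clozel, M.~Harris and R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES \textbf{108} (2008).

\bibitem{DT} A.~Dotto and J.~Thorne, \emph{On the modularity of residually reducible Galois representations of rank 2}, arXiv:2610.41764.

\bibitem{FM} J.-M.~Fontaine and B.~Mazur, \emph{Geometric Galois representations}, in Elliptic curves, modular forms, and Fermat's last theorem, International Press, 1995.

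\bibitem{FPR} J.-M.~Fontaine and B.~Perrin-Riou, \emph{Autour des conjectures de Bloch et Kato: cohomologie galoisienne et valeurs de fonctions $L$}, in Motives, Proc. Sympos. Pure Math. \textbf{55}, Part~1, 1994.

\bibitem{GHTT} R.~Guralnick, F.~Herzig, R.~Taylor and J.~Thorne, \emph{Adequate subgroups}, appendix to J.~Thorne, \emph{On the automorphy of $l$-adic Galois representations with small residual image}, J. Inst. Math. Jussieu \textbf{11} (2012).

\bibitem{Harris} M.~Harris, \emph{Potential automorphy of odd-dimensional symmetric powers of elliptic curves and applications}, in Algebra, arithmetic, and geometry II, Progr. Math. \textbf{270}, 2009.

\bibitem{Jiang} Y.~Jiang, \emph{Classicality for Hilbert modular forms}, arXiv:2605.18426.

\bibitem{MT} K.~Miagkov and J.~Thorne, \emph{Automorphy lifting with adequate image}, Forum Math. Sigma \textbf{11} (2023), e8.

\bibitem{NT} J.~Newton and J.~Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. \textbf{25} (2023).

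\bibitem{Pat} S.~Patrikis, \emph{Variations on a theorem of Tate}, Mem. Amer. Math. Soc. \textbf{258} (2019).

\bibitem{PT} S.~Patrikis and R.~Taylor, \emph{Automorphy and irreducibility of some $l$-adic representations}, Compos. Math. \textbf{151} (2015).

\bibitem{Qian} L.~Qian, \emph{Potential automorphy for $\GL_n$}, Invent. Math. \textbf{231} (2023).

\bibitem{Th1} J.~Thorne, \emph{On the vanishing of adjoint Bloch--Kato Selmer groups of irreducible automorphic Galois representations}, Pure Appl. Math. Q. \textbf{18} (2022).

\bibitem{Th2} J.~Thorne, \emph{Towards the Fontaine--Mazur conjecture for $\GL_2$}, arXiv:2608.07186.

\end{thebibliography}

\end{document}
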